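\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Hi}{\mathsf{H}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}

\title{The largest error in the local semicircle law\\ for Gaussian $\beta$-ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For every $\beta>0$, we show that the largest difference between the eigenvalue counting function of the Gaussian $\beta$-ensemble and its semicircle prediction is $\frac1\pi\sqrt{2/\beta}\,(\log n-\frac34\log\log n)$, plus a term that converges in law to a randomly shifted Gumbel variable. The supremum is over the whole real line. We prove the corresponding statement for the logarithm of the characteristic polynomial in the bulk, and show that it extends to the edges exactly when $\beta<38+12\sqrt{10}$. The main tool is a coupling of the Gaussian and circular ensembles under which the particles in a macroscopic interval differ by a smooth displacement, up to a vanishing fraction of their spacing.
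\end{abstract}

\section{Introduction}
Fix $\beta>0$ and let $\lambda_1<\dots<\lambda_n$ follow the Gaussian $\beta$-ensemble, with density proportional to
\[\prod_{j<k}|\lambda_j-\lambda_k|^\beta\exp\Big(-\beta n\sum_j\lambda_j^2\Big).\]
The limiting eigenvalue density is $\rho_{sc}(x)=\frac2\pi\sqrt{1-x^2}\,\mathbf 1_{[-1,1]}(x)$, and we write $F$ for its distribution function. A local semicircle law compares the Stieltjes transforms
\[s_n(z)=\frac1n\sum_j\frac1{\lambda_j-z},\qquad s_{sc}(z)=\int\frac{\rho_{sc}(x)}{x-z}\,dx\]
close to the real axis. Their difference at all scales is encoded in the errors of the counting function and of the logarithmic potential,
\[h_n(E)=\#\{j:\lambda_j\le E\}-nF(E),\qquad L_n(z)=\int\log|z-x|\,dh_n(x).\]
Indeed, $L_n-i\pi h_n$ is the boundary value of a primitive of $n(s_{sc}-s_n)$, and
\begin{equation}\label{eq:sh}
|s_n(z)-s_{sc}(z)|=\frac1n\Big|\int\frac{h_n(x)}{(x-z)^2}\,dx\Big|\le\frac{\pi\sup|h_n|}{n\,\Im z}.
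\end{equation}

Using the tridiagonal model, Sosoe and Wong \cite{SW} proved that $s_n-s_{sc}=o(1)$ in the bulk for $\Im z>n^{-1+\epsilon}$; see also Bourgade, Erd\H os and Yau \cite{BEY}. Bourgade, Mody and Pain \cite{BMP} obtained the optimal order $1/(n\Im z)$ at each fixed $z$. The leading order of the maximum of $h_n$ was found by Claeys, Fahs, Lambert and Webb \cite{CFLW} for $\beta=2$. Bourgade, Lopatto and Zeitouni \cite{BLZ} found it in the bulk for all $\beta$, for both $h_n$ and $L_n$. Put
\[\kappa=\sqrt{\beta/2},\qquad m_n=\log n-\tfrac34\log\log n .\]
Augeri and Zeitouni \cite{AZ} proved that $\kappa\max L_n=m_n+o(\log\log n)$ in probability, away from $0$ and $\pm1$. To our knowledge, the second order term for $h_n$ and tightness for either field have remained open, even for $\beta=2$.

Following the predictions of Fyodorov, Hiary and Keating \cite{FHK} and of Fyodorov and Simm \cite{FS}, it was conjectured in \cite[Section 1.3]{BMP} that both centered maxima, taken over the whole spectrum, converge to randomly shifted Gumbel variables. See also \cite[Problem 1]{BLZ}. For the circular ensembles, tightness is due to Chhaibi, Madaule and Najnudel \cite{CMN}, convergence to Paquette and Zeitouni \cite{PZ}, and the identification of the shift to Lambert, Najnudel, Paquette and Zeitouni \cite{LNPZ}.

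We settle the conjecture for the Gaussian ensembles. Below, $G,G^+,G^-$ are standard Gumbel variables, independent of each other and of all else. The set $I$ is a closed interval whose intersection with $(-1,1)$ has positive length.

\begin{theorem}\label{thm:count}
For every $\beta>0$ there are finite random measures $Z^+,Z^-$ on $(-1,1)$, almost surely of full support, such that for every $I$, including $I=\R$,
\[\Big(\pi\kappa\sup_Ih_n-m_n,\ \pi\kappa\sup_I(-h_n)-m_n\Big)\Longrightarrow\tfrac12\big(G^++\log Z^+(I),\ G^-+\log Z^-(I)\big).\]
In particular,
\[\pi\kappa\sup_{E\in\R}\big|\#\{j:\lambda_j\le E\}-nF(E)\big|-\log n+\tfrac34\log\log n\Longrightarrow\tfrac12\big(G+\log(Z^+(\R)+Z^-(\R))\big).\]
\end{theorem}

\begin{theorem}\label{thm:pot}
For every $\beta>0$ there is a locally finite random measure $Z$ on $(-1,1)$, almost surely of full support, such that for $I\subset(-1,1)$,
\[\kappa\max_IL_n-m_n\Longrightarrow\tfrac12\big(G+\log Z(I)\big).\]
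Suppose instead that $I\subset[-1,1]$ contains $1$ or $-1$. If $\beta<38+12\sqrt{10}$, then $Z$ is finite and the same convergence holds. If $\beta\ge38+12\sqrt{10}$, the left side is not tight.
\end{theorem}

The next statement follows from Theorem \ref{thm:count}, from \eqref{eq:sh}, and from a Taylor expansion of $h_n(\lambda_j)=j-nF(\lambda_j)$.

\begin{corollary}
Let $t_n\to\infty$. With probability tending to one,
\[|s_n(z)-s_{sc}(z)|\le\frac{m_n+t_n}{\kappa\,n\,\Im z}\qquad\text{for all $z$ with }\Im z>0.\]
Moreover, if $F(\gamma_j)=j/n$ and $0<u<1/2$, then the following sequence is tight:
\[\pi\kappa\max_{un\le j\le(1-u)n}n\rho_{sc}(\gamma_j)|\lambda_j-\gamma_j|-m_n.\]
\end{corollary}

\begin{rmk}
We do not compute the laws of $Z$ and $Z^\pm$, so the explicit distribution predicted in \cite{FS} is not proved here. Among the results on circular maxima, our proof of tightness uses only \cite{CMN}. The limit laws also use \cite{PZ}, and the fact that the circular shift has infinite mean \cite{LNPZ}.
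\end{rmk}

We do not repeat the branching analysis of these works, but transfer its conclusions. After the a priori bounds of Section \ref{sec:apriori}, we change variables so that the eigenvalue density is constant. We run the Langevin dynamics \emph{in the new variables}, with the same noise as a Dyson Brownian motion on the circle. After a time of order one, the two configurations differ by a smooth function. Section \ref{sec:tight} deduces tightness from this estimate, and Section \ref{sec:coupling} proves the estimate. Section \ref{sec:conv} passes from tightness to convergence.

Several ingredients have precedents. Changes of variables between $\beta$-ensembles appear in Shcherbina \cite{Sh}. Coupling by a common noise, followed by homogenization, comes from \cite{BEYY,LSY}. Characteristics are used as in \cite{HL,B}, and Section \ref{sec:pointwise} is an $\ell^q$ version of the maximum principle argument in \cite{B}. A coupling is used in \cite{BLZ} to compare the maxima for Gaussian-divisible and Gaussian matrices.

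\section{Notation}
\begin{defn}
The \emph{circular $\beta$-ensemble} consists of $N$ points of $\T=\R/\mathbb Z$ with density proportional to $\prod_{j<k}|\sin\pi(y_j-y_k)|^\beta$. We lift them to an increasing sequence with $y_{j+N}=y_j+1$ and set
\begin{gather*}
h^y(a)=\max\{j:y_j\le a\}-Na,\qquad \bar h=\int_0^1h^y=\frac N2-\sum_{j=1}^Ny_j,\\
h^\circ=h^y-\bar h,\qquad L^\circ(a)=\sum_{j=1}^N\log|2\sin\pi(a-y_j)|.
\end{gather*}
\end{defn}
A shift of the labels changes $\bar h$ by an integer and leaves $h^\circ$ unchanged. We have $L^\circ(a)-i\pi h^\circ(a)=\sum_{j=1}^N\log(1-e^{2\pi i(a-y_j)})$. We treat three \emph{types} of field together:
\[(\cF_n,\cF^\circ)=(\pi h_n,\pi h^\circ),\qquad(-\pi h_n,-\pi h^\circ)\qquad\text{or}\qquad(L_n,L^\circ).\]

\begin{theorem}\label{thm:circ}
For the circular ensemble:
\begin{enumerate}
\item[(a)] \cite[Theorem 1.2]{CMN} For each type, $\kappa\sup_\T\cF^\circ-m_N$ is tight.
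\item[(b)] \cite[Section 2]{CMN} $\E e^{\pm\pi h^\circ(a)}\le N^C$.
\item[(c)] \cite{JM} The Fourier coefficients of $h^\circ$ satisfy $\E|\hat h^\circ_k|^2\le C/|k|$. For $k\ge1$ they converge jointly to independent centered complex Gaussians with variances $1/(2\pi^2\beta k)$.
\end{enumerate}
\end{theorem}

\begin{defn}
Fix $0<\delta\le1/100$ and put $J_k=[k\delta,1-k\delta]$. A \emph{window} is a pair of integers $(p,N)$ with $N\geq 2$ and $0\le p\le\min(n-N,2N^2)$. A \emph{chart} for it is a smooth increasing diffeomorphism $T$ of $\R$, affine near $\pm\infty$, with $nF(T(a))=p+Na$ on $J_1$. We set
\[x_j=T^{-1}(\lambda_{p+j}),\quad h^x=h_n\circ T,\quad\ell=T'(\tfrac12),\quad z_*=T(\tfrac12)+i\ell,\quad\Lambda=\log(2+p/N).\]
\end{defn}
Thus $dh^x=\sum_j\delta_{x_j}-N\,da$ on $J_1$. Near $0$ we have $(F^{-1})'(u)\asymp u^{-1/3}$ and $|(F^{-1})^{(k)}(u)|\le C_ku^{2/3-k}$, and symmetrically near $1$. Hence, uniformly over all windows,
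\[T'\ge c\ell\ \text{ and }\ |T^{(k)}|\le C_k\ell\quad\text{on }J_1\quad(k\ge1),\qquad cN/n\le\ell\le C.\]
If $p=0$, then $\ell\asymp(N/n)^{2/3}$.

\begin{defn}
An event holds with \emph{overwhelming probability} if it fails with probability $O(N^{-D})$ for every $D$, uniformly over windows and charts.
\end{defn}
For instance, Theorem \ref{thm:circ}(b) and a union bound over a grid of mesh $1/N$ give $\sup|h^\circ|\le N^\epsilon$ with overwhelming probability, for every $\epsilon>0$.

We write $\|\cdot\|_q$ for the $L^q(\PP)$ norm when $q<\infty$, and
\[\Hi f(a)=\mathrm{p.v.}\!\int\frac{f(b)}{a-b}\,db,\qquad P_\eta(a)=\frac1\pi\frac\eta{a^2+\eta^2},\qquad\|h\|_*=\sup_f\Big|\int fh\Big|.\]
The last supremum is over $f$ supported in $J_2$ with $\|f\|_{C^3}\le1$. We fix smooth cutoffs $\chi,\chi_0,\chi_1$ with values in $[0,1]$. They are supported in $J_4,J_6,J_{13}$ and equal $1$ on $J_5,J_7,J_{14}$, respectively. Constants may depend on $\beta$, $\delta$ and the order of a moment, but not on the window.

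\section{Local semicircle law in a window}\label{sec:apriori}
We begin with a version of the local law of \cite{BMP} that holds in the whole half plane. Like theirs, the proof uses the loop equation.

\begin{lemma}\label{lem:ll}
Let $z=E+i\eta$ with $\eta>0$, and let $d=\operatorname{dist}(E,[-1,1])$. For every $q\ge1$,
\[\|s_n(z)-s_{sc}(z)\|_q\le C\,\frac{(1+d/\eta)^{1/2}}{n\eta}.\]
\end{lemma}
\begin{proof}
Write $s=s_n(z)$, $w=\sqrt{z-1}\sqrt{z+1}$, $m=s_{sc}(z)=2(w-z)$ and $\tilde m=-2(w+z)$. Put $P=s^2+4zs+4=(s-m)(s-\tilde m)$. Integration by parts against the vector field $(1/(\lambda_k-z))_k$ gives, for smooth $\Psi$ of moderate growth,
\begin{equation}\label{eq:loop}
\E[\Psi P]=\frac1n\Big(1-\frac2\beta\Big)\E[\Psi s']+\frac2{\beta n^2}\E\sum_k\frac{\partial_k\Psi}{\lambda_k-z}.
\end{equation}
For an integer $q$, take $\Psi=(s-m)^{q-1}\overline{(s-m)}^q/(s-\tilde m)$, so that $\Psi P=|s-m|^{2q}$. We have
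\[|s'|\le\frac{\Im s}\eta,\qquad\frac1n\sum_k|\lambda_k-z|^{-3}\le\frac{\Im s}{\eta^2},\qquad|s-\tilde m|\ge\Im s+2\Im w.\]
In particular $|s-m|/|s-\tilde m|\le1+2|w|/\Im w\le C(1+d/\eta)$. Therefore
\[\E|s-m|^{2q}\le\frac C{n\eta}\E|s-m|^{2q-1}+\frac{C(1+d/\eta)}{(n\eta)^2}\E|s-m|^{2q-2},\]
and H\"older's inequality concludes the proof.
\end{proof}

Let $f$ be supported in $[E_0-r,E_0+r]$, where $E_0\in[-1,1]$ and $r>0$. It has an extension $\tilde f$, supported in $|\Im z|\le r$, with $|\bar\partial\tilde f|\le C\|f''\|_\infty|\Im z|$. The Helffer--Sj\"ostrand formula and Lemma \ref{lem:ll} give
\begin{equation}\label{eq:hs}
\Big\|\int f\,dh_n\Big\|_q\le Cr^2\|f''\|_\infty.
\end{equation}
By \cite[Corollary 1.6]{BMP}, $\PP(\max|\lambda_j|>1+tn^{-2/3})\le Ce^{-ct^{3/4}}$ for $0\le t\le n^{2/3}$. By \eqref{eq:hs}, the number of eigenvalues in each dyadic shell outside $[-1,1]$ has bounded moments. Apply H\"older's inequality to each shell, and bound the number of eigenvalues outside $[-2,2]$ by $n$ on the event that there is one. This yields
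\begin{equation}\label{eq:out}
\big\|\#\{j:|\lambda_j|\ge1+n^{-2/3}\}\big\|_q\le C.
\end{equation}

\begin{lemma}\label{lem:win}
The following hold in every window, for all $q\ge1$ and $\epsilon>0$.
\begin{enumerate}
\item[(a)] If $|f^{(k)}(\lambda)|\le\ell\,|\lambda-z_*|^{-1-k}$ for $k=0,1,2$, then $\|\int f\,dh_n\|_q\le C$.
\item[(b)] $\big\|\,\|h^x\|_*\big\|_q\le C\Lambda$.
\item[(c)] $\sup_{J_2}|h^x|\le N^\epsilon$ with overwhelming probability.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), use a dyadic partition of unity around $T(1/2)$. By \eqref{eq:hs}, the piece at scale $2^l\ell$ contributes $O(2^{-l})$.

Next let $E\in T(J_1)$ and $r\le C\ell$. Let $\phi$ be constant to the left of $[E-r,E+r]$ and zero to its right, with $|\phi|+r^2|\phi''|\le C$. The distance from $E$ to $-1-n^{-2/3}$ is at most $R=C\ell(1+p/N)$. A dyadic partition splits $\phi$ into $O(\log(2+R/r))$ pieces covered by \eqref{eq:hs} and a remainder covered by \eqref{eq:out}. Thus $\|\int\phi\,dh_n\|_q\le C\log(2+R/r)$.

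With $r\asymp\ell$, integration by parts gives $\|\int fh^x\|_q\le C\Lambda\|f\|_{C^1}$ for $f$ supported in $J_1$. A function in the definition of $\|\cdot\|_*$ is a fixed cutoff times a Fourier series with coefficients $O((1+|k|)^{-3})$, so (b) follows. With $r=\ell/N$, squeezing an indicator between two functions $\phi$ gives $\|h^x(a)\|_q\le C\log N$ on $J_2$. A union bound over a grid proves (c).
\end{proof}

The next lemma is the source of the threshold in Theorem \ref{thm:pot}.

\begin{lemma}\label{lem:edgeval}
In every window, $\|L_n(z_*)\|_2\le C\log(2n/N)$. If $p=0$, then
\[\Big\|L_n(z_*)-\frac16\Big(1-\frac2\beta\Big)\log\frac nN\Big\|_4\le C\sqrt{\log(2n/N)}.\]
\end{lemma}
\begin{proof}
Keep the notation of Lemma \ref{lem:ll}, with $z=z_\eta=-1+i\eta$, and let $cn^{-2/3}\le r\le C$. Since $m-\tilde m=4w$,
\[L_n(z_r)=\Re\,i\int_r^\infty n(s-m)\,d\eta=\Re\,i\int_r^\infty\frac{nP-n(s-m)^2}{4w}\,d\eta.\]
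Using $m'=-m/w$ and $m=2+O(\sqrt\eta)$, we find
\[M_r:=\Big(1-\frac2\beta\Big)\Re\,i\int_r^\infty\frac{m'}{4w}\,d\eta=\frac14\Big(1-\frac2\beta\Big)\log\frac1r+O(1).\]
Let $V=L_n(z_r)-M_r$ and apply \eqref{eq:loop} with $\Psi=V^3$. By Lemma \ref{lem:ll} and Cauchy's formula, $n(s-m)^2$ and $s'-m'$ are $O(1/(n\eta^2))$ in $L^4$. Also $|w|\ge\sqrt\eta$ and $|\partial_kV|\le|\lambda_k-z_r|^{-1}$. Integrating in $\eta$, we obtain
\[\E V^4\le C\|V\|_4^3+C\,\E\Big[\frac{V^2}n\sum_k|\lambda_k-z_r|^{-3/2}\Big]\le C\|V\|_4^3+C\|V\|_4^2\int_r^\infty\frac{\|\Im s\|_2}{\eta^{3/2}}\,d\eta.\]
Since $\|\Im s\|_2\le C\min(\sqrt\eta,1)+C/(n\eta)$, this gives $\|V\|_4^2\le C(1+|\log r|)$.

If $p=0$, take $r=\ell$. Integrating Lemma \ref{lem:ll} from $z_\ell$ to $z_*$ costs $O(1)$. In general, take $r=1$. Moving horizontally and then vertically from $z_1$ to $z_*$ costs $O(1+|\log\ell|)$.
\end{proof}

\section{Semicircle law at the level of tightness}\label{sec:tight}
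Fix a window and a chart. Let $\beta b^x_j$ and $\beta b^y_j$ be the $j$-th partial derivatives of the log-densities of $x$ and of $(y_1,\dots,y_N)$. Consider
\begin{equation}\label{eq:sde}
\begin{aligned}
dx_j&=\sqrt{\tfrac2{\beta N}}\,dB_j+\tfrac1Nb_j^x\,dt&&(1-p\le j\le n-p),\\
dy_j&=\sqrt{\tfrac2{\beta N}}\,dB_j+\tfrac1Nb_j^y\,dt&&(1\le j\le N).
\end{aligned}
\end{equation}
The initial data are any coupling of the two ensembles, independent of the standard Brownian motions $B_j$. We label $y$ so that $\bar h_0\in[0,1)$.

The drift $b_j^x$ is $\sum_{k\ne j}(x_j-x_k)^{-1}$ plus a Lipschitz function, and $y$ is circular Dyson Brownian motion. For every $\beta>0$, both systems have unique ordered strong solutions, with drifts that are locally integrable in time \cite{CL1,CL2}. Being gradient dynamics started from their Gibbs measures, they are stationary and reversible (up to relabelling, in the case of $y$). The drifts of the $y_j$ sum to zero, so $\bar h_t-\bar h_0$ is a Brownian motion of variance $2t/\beta$.

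\begin{proposition}\label{prop:coupling}
Fix $\tau\in(0,1]$ and let $\tau_N=\tau+N^{-1/2}\log^2N$. There is a random function $g$ on $J_8$ of the form
\begin{equation}\label{eq:g}
g=P_{\pi\tau}*[\chi_0(h_0^y-h_0^x)]+e,\qquad\E\|e\|_{C^2}^2\le C\Lambda^2\tau^2,
\end{equation}
where $C$ does not depend on $\tau$, with the following property. With probability at least $1-C_\tau/N$, we have $\|g\|_{C^2}\le N^{1/100}$ and
\begin{equation}\label{eq:close}
\big|N(x_j(\tau_N)-y_j(\tau_N))-g(j/N)\big|\le N^{-1/5}\qquad\text{whenever }j/N\in J_{12}.
\end{equation}
\end{proposition}
By Lemma \ref{lem:win}(b) and Theorem \ref{thm:circ}(c), \eqref{eq:g} implies $\E\|g\|_{C^2}^2\le C_\tau\Lambda^2$.

\begin{rmk}\label{rmk:many}
Suppose that adjacent windows $(p+lN,N)$ have charts $T(\cdot+l)$ for a single $T$. Their equations for $x$ then agree up to translation. One Gaussian ensemble can therefore be coupled with one circular ensemble in each window. These circular ensembles are driven by disjoint sets of Brownian motions.
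\end{rmk}

We postpone the proof of Proposition \ref{prop:coupling} to the next section, and first deduce tightness from it. Write $u\approx u'$ on $J$ if
\[u(a)\le CN^{-1/20}+\sup_{|a'-a|\le N^{-1/3}}u'(a')\qquad\text{for all }a\in J,\]
and the same holds with $u$ and $u'$ exchanged. According to the type, let $\A h$ denote $\pi h$, $-\pi h$ or $\Hi(\chi_1h)$.

\begin{lemma}\label{lem:det}
Let $x,y$ be strictly increasing configurations satisfying \eqref{eq:close}. Suppose that $\sup_{J_2}|h^x|$, $\sup_{J_2}|h^y|$ and $\|g\|_{C^1}$ are at most $N^{1/100}$. Then, for large $N$, $\A h^x\approx\A h^y-\A g$ on $J_{14}$.
\end{lemma}
\begin{proof}
The functions $h^x,h^y$ decrease between particles and jump by one at each particle. Moreover $h^x(x_j)=h^y(y_j)-N(x_j-y_j)$. This proves the claim for the first two types.

For the third type, put $\epsilon=1/100$ and $\eta_0=N^{-11/10}$. For $h=h^x$ or $h^y$, consider the Poisson extension of $\Hi(\chi_1h)$,
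\[U(z)=\Re\int\frac{\chi_1(b)h(b)}{z-b}\,db=\int\log|z-b|\,d(\chi_1h)(b).\]
It satisfies $|U(a+i\eta_0)|\le CN^\epsilon\log N$. Since $d(\chi_1h)\ge-CN\,db$, we have $\partial_\eta U(a+i\eta)\ge-CN$. Thus, for all real $a$,
\begin{equation}\label{eq:up}
U(a)\le U(a+i\eta_0)+CN\eta_0.
\end{equation}
In particular $U\le CN^\epsilon\log N$ on $\R$. The kernel $P_{\eta_0}$ has mass $O(N^{-3/5})$ outside $[-N^{-1/2},N^{-1/2}]$, so
\begin{equation}\label{eq:down}
U(a+i\eta_0)\le\sup_{|a'-a|\le N^{-1/2}}U(a')+CN^{-1/2}.
\end{equation}
It remains to compare $U^x$ and $U^y$ at height $\eta_0$. Let $\Theta(b)=b-g(b)/N$, $a\in J_{13}$ and $z=a+i\eta_0$. The points $\Theta^{-1}(y_j)$ have centered counting function $h^y\circ\Theta-g$, and they lie within $CN^{-6/5}$ of the $x_j$. Replacing $h^x$ by $h^y\circ\Theta-g$ therefore changes $U^x(z)$ by at most
\[CN^{-6/5}\sum_{j/N\in J_{12}}|z-x_j|^{-1}\le CN^{-6/5}\big(N^\epsilon/\eta_0+N\log N\big).\]
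Now substitute $b'=\Theta(b)$, and use $\Theta(a)+i\eta_0-\Theta(b)=(z-b)(1+O(N^{\epsilon-1}))$. The result is
\[U^x(a+i\eta_0)=U^y(\Theta(a)+i\eta_0)-\Hi(\chi_1g)(a)+O(N^{-1/20}).\]
Together with \eqref{eq:up} and \eqref{eq:down}, this proves the lemma.
\end{proof}

Near $J_{15}$, write $\cF_n\circ T=\A h^x+R^x$ and $\cF^\circ=\A h^\circ+R^y$. For the first two types $R^x=R^y=0$, and we set $\omega=0$. For the third type we set $\omega=L_n(z_*)$, and
\begin{align*}
R^x(a)-\omega&=\int\Big[\log\frac{|T(a)-T(b)|}{|z_*-T(b)|}-\chi_1(b)\log|a-b|\Big]dh^x(b)-\int\chi_1'(b)\log|a-b|\,h^x(b)\,db,\\
R^y(a)&=\int_0^1\Big[\pi\cot\pi(a-b)-\frac{\chi_1(b)}{a-b}\Big]h^\circ(b)\,db.
\end{align*}
All these kernels are smooth. As functions of $\lambda=T(b)$, the first bracket and its $a$-derivatives satisfy the hypothesis of Lemma \ref{lem:win}(a), up to a constant. By Sobolev's inequality, $\|R^x-\omega\|_{C^1}$ is $O(\Lambda)$ in every $L^q$. By Theorem \ref{thm:circ}, $\|R^y\|_{C^1}$ is $O(1)$ in $L^2$, and is at most $N^{1/100}$ with overwhelming probability.

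Combining this with Proposition \ref{prop:coupling} and Lemma \ref{lem:det}, we obtain the following comparison. At time $\tau_N$, with probability at least $1-C_\tau/N$,
\begin{equation}\label{eq:compare}
\cF_n\circ T\approx\cF^\circ+Q\ \text{ on }J_{15},\qquad\text{where }Q=R^x-R^y-\A(g-\bar h_{\tau_N}).
\end{equation}
Moreover $\E\|Q-\omega\|_\infty^2\le C_\tau\Lambda^2$, the norm being taken on a fixed neighbourhood of $J_{15}$. For the rest of this section we take $\tau=1$ and independent initial data.

\begin{proposition}\label{prop:bulk}
For each type and each $I\subset(-1,1)$, the sequence $\kappa\sup_I\cF_n-m_n$ is tight.
\end{proposition}
\begin{proof}
In windows with $N\asymp n$, the variable $\|Q\|_\infty$ is tight by Lemma \ref{lem:edgeval}, and $m_N-m_n=O(1)$. For the upper bound, use the window $(0,n)$ with $\delta$ so small that $I\subset T(J_{15})$, and apply \eqref{eq:compare} and Theorem \ref{thm:circ}(a).

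For the lower bound, use a window with $N\asymp n$ and $[p,p+N]\subset nF(I)$. By rotation invariance, $\sup_\T\cF^\circ=\sup_{J_{15}}\cF^\circ$ with probability at least $1-30\delta$. Apply the same two results, and note that $\delta$ is arbitrary.
\end{proof}

Near the edges we need a summable tail bound. The coupling allows us to derive one from tightness alone.

\begin{lemma}\label{lem:tail}
For each type and all $t\ge1$, we have $\PP(\kappa\sup_\T\cF^\circ>m_N+t)\le C(t^{-3/2}+N^{-3/4})$.
\end{lemma}
\begin{proof}
We may assume $t_0\le t\le\sqrt N$, where $t_0$ is a large constant. Let $k=\lceil t^2\rceil$ and $n=3kN$. As in Remark \ref{rmk:many}, couple the windows $((k+l)N,N)$, $0\le l<k$, with independent circular ensembles.

Let $A_l$ be the event that $\kappa\sup_{J_{15}}\cF^\circ>m_N+t$ for the $l$-th of them, and put $r=\PP(A_l)$. By rotation invariance, the probability in the lemma is at most $2r$. Let $A_l'$ be the event that, in the $l$-th window, \eqref{eq:compare} fails or $\kappa(\|Q\|_\infty+1)>t/2$. By Chebyshev's inequality and Lemma \ref{lem:edgeval},
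\[\PP(A_l')\le r':=C(t^{-2}\log^2t+N^{-1}).\]
Suppose that $r>\max(10r',1/k)$, and consider the first $\lceil1/r\rceil\le k$ windows. Among them, some $A_l$ occurs with probability at least $1-1/e$, while some $A_l'$ occurs with probability at most $1/5$. So, with probability at least $2/5$,
\[\kappa\sup_{1/3\le F(E)\le2/3}\cF_n(E)\ge m_N+t/2\ge m_n+t/2-\log(3k).\]
For large $t_0$ this contradicts Proposition \ref{prop:bulk}. Hence $r\le\max(10r',1/k)$.
\end{proof}

Let $\alpha=0$ for the first two types, and $\alpha=\frac\kappa6(1-\frac2\beta)=\frac16(\kappa-\kappa^{-1})$ for the third. In the latter case, $\alpha<1$ is equivalent to $\kappa<3+\sqrt{10}$, that is, to $\beta<38+12\sqrt{10}$.

\begin{proposition}\label{prop:edge}
Suppose that $\alpha<1$. For every $s\in\R$,
\[\lim_{u\downarrow0}\limsup_{n\to\infty}\PP\Big(\kappa\sup_{|E|\ge1-u}\cF_n(E)>m_n+s\Big)=0,\]
where for the third type the supremum is restricted to $|E|\le1$.
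\end{proposition}
\begin{proof}
By symmetry it is enough to treat the left edge. Use the windows $(0,N_j)$, where $N_j=\lfloor2^{-j}n\rfloor$ and $j_0\le j\le j_1$. Here $j_1$ is the last index with $N_j\ge\sqrt{\log n}$. The images of $J_{15}$ cover the set $\{N_{j_1}/2\le nF(E)\le N_{j_0}/2\}$. We have
\[m_n-m_{N_j}\ge\Big(1-\frac3{4\log N_j}\Big)\log\frac n{N_j},\]
so $m_n-m_{N_j}-\alpha\log(n/N_j)\ge4cj$ for large $n$.

If $\kappa\cF_n\circ T$ exceeds $m_n-cj$ on $J_{15}$ in the $j$-th window, then either \eqref{eq:compare} fails or one of
\[\kappa\sup\cF^\circ-m_{N_j},\qquad\kappa(\|Q-\omega\|_\infty+1),\qquad\kappa\omega-\alpha\log(n/N_j)\]
exceeds $cj$. By Lemmas \ref{lem:tail} and \ref{lem:edgeval}, this has probability at most $C(j^{-3/2}+N_j^{-3/4})$. The sum over $j$ is at most $Cj_0^{-1/2}+o(1)$.

It remains to consider $E\le E_*=T(1/2)$ in the last window, where $N=O(\sqrt{\log n})$. There $|h_n(E)|\le N/2+|h_n(E_*)|$, which is at most $N$ with probability tending to one. For $-1\le E\le E_*$,
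\[L_n(E)\le L_n(E+i\ell)+n\int_0^\ell\Im s_{sc}(E+i\eta)\,d\eta\le L_n(E+i\ell)+CN.\]
By Lemma \ref{lem:ll}, the supremum of $|L_n(E+i\ell)-L_n(z_*)|$ over these $E$ is tight. By Lemma \ref{lem:edgeval}, $\kappa L_n(z_*)/\log n\to\alpha<1$ in probability. This completes the proof.
\end{proof}

\section{Proof of the coupling estimate}\label{sec:coupling}
In this section we prove Proposition \ref{prop:coupling}. Let $\epsilon>0$ be small, and let $N$ be large. We write $A\prec B$, or $A=O_\prec(B)$, if $|A|\le N^{C\epsilon}B$ with an absolute constant $C$. We put
\[v_j=N(x_j-y_j),\qquad\eta=N^{-1/2}.\]

\subsection{Rigidity and the local form of the drift}
We use the forward--backward decomposition of Lyons and Zheng \cite{LZ}. The reversed process $x(2-t)$ solves the same equation as $x$, with other Brownian motions $\hat B_j$. Subtracting the two equations cancels the drift:
\[x_j(t)-x_j(s)=(2\beta N)^{-1/2}\big[B_j(t)-B_j(s)-\hat B_j(2-s)+\hat B_j(2-t)\big].\]
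Hence, with overwhelming probability, none of $x_1,\dots,x_N$ moves by more than $1/N$ during any time interval of length $N^{-2}$ in $[0,2]$. The same holds for $y$, since this statement does not depend on the labelling. Applying the fixed-time bounds on a grid of times, we obtain with overwhelming probability
\begin{equation}\label{eq:rig}
|h^x_t(a)|+|h_t^y(a)|+|Nx_j(t)-j|+|Ny_j(t)-j|\prec1\qquad(t\le2;\ a,\,j/N\in J_3).
\end{equation}

Next, we have
\[b_j^x=\sum_{k\ne j}\frac{T'(x_j)}{T(x_j)-T(x_k)}-2nT(x_j)T'(x_j)+\frac{T''(x_j)}{\beta T'(x_j)},\]
and $\Hi\rho_{sc}(E)=2E$ on $(-1,1)$. So, whenever $x_j\in J_6$,
\begin{equation}\label{eq:drift}
b_j^x=\sum_{k\ne j}\frac{\chi(x_k)}{x_j-x_k}-N\,\Hi\chi(x_j)+\xi^x(x_j),
\end{equation}
where
\[\xi^x(a)=\int\mathcal K(a,b)\,dh^x(b)-\mathcal K(a,a)+\frac{T''(a)}{\beta T'(a)},\qquad\mathcal K(a,b)=\frac{T'(a)}{T(a)-T(b)}-\frac{\chi(b)}{a-b}.\]
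Formula \eqref{eq:drift} also holds for $y$, with $\xi^y(a)=\int_0^1[\pi\cot\pi(a-b)-\chi(b)/(a-b)]\,dh^y(b)$. Inside the window, the two equations thus differ only through the smooth functions $\xi^x$ and $\xi^y$. Set
\[K_t=1+\|\xi_t^x\|_{C^3(J_6)}+\|\xi_t^y\|_{C^3(J_6)}+\|h_t^x\|_*+\|h_t^y\|_*.\]
Lemma \ref{lem:win}(a) applies to $\mathcal K$ and all its $a$-derivatives. By Sobolev's inequality, Lemma \ref{lem:win}(b) and Theorem \ref{thm:circ}, we have for $t\le2$ and every $q$
\begin{equation}\label{eq:K}
\|K_t\|_2\le C\Lambda,\qquad\|K_t\|_q\le C_qN^\epsilon.
\end{equation}
In particular $K_0+\int_0^2K_t^2\,dt\prec1$ with overwhelming probability.

\subsection{Local averages of the displacement}
For $\Re z\in J_8$ and $0<\Im z\le10$, define
\[\psi_z(a)=\frac{\chi_0(a)}{a-z},\qquad S_t(z)=\int\psi_z\,(h_t^y-h_t^x).\]
Under \eqref{eq:rig} we have $S_t(z)=\sum_j\int_{y_j}^{x_j}\psi_z$. Therefore
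\begin{equation}\label{eq:avg}
\frac1\pi\Im S_t(a+i\eta)=\frac1N\sum_j\chi_0(j/N)P_\eta(j/N-a)v_j(t)+O_\prec\Big(\frac1{N\eta}\Big).
\end{equation}

\begin{lemma}\label{lem:avg}
There is a function $g$ satisfying \eqref{eq:g} and determined by the processes up to time $\tau$, such that with overwhelming probability $\|g\|_{C^2}\prec1$ and
\begin{equation}\label{eq:avg2}
\frac1\pi\Im S_t(j/N+i\eta)-g(j/N)\prec N^{-1/4}\qquad(\tau\le t\le\tau_N,\ j/N\in J_8).
\end{equation}
\end{lemma}
\begin{proof}
Let $z=z_t$ move with velocity $-i\pi$, as long as $\Im z\ge\eta$. Write $\psi=\psi_{z_t}$ and
\[\Delta(a,b)=\chi(a)\chi(b)\frac{\psi(a)-\psi(b)}{a-b}.\]
Note that $\int\Delta(a,b)\,db=\psi\,\Hi\chi-\chi\,\Hi\psi$. Symmetrize the double sum coming from \eqref{eq:drift}, and insert $\sum_j\delta_{x_j}=N\,da+dh^x$. The terms containing $\Hi\chi$ cancel, leaving
\[\sum_j\psi(x_j)b_j^x=N\int(\chi\Hi\psi)'h^x+\frac12\iint\Delta\,dh^xdh^x-\frac12\sum_j\psi'(x_j)+\sum_j\psi(x_j)\xi^x(x_j).\]
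It\^o's formula therefore gives
\begin{equation}\label{eq:ito}
-d\int\psi h^x=\sqrt{\tfrac2{\beta N}}\sum_j\psi(x_j)\,dB_j+\Big[\int u_zh^x+\int\psi\xi^x+\frac{\mathrm{Err}}N\Big]dt,
\end{equation}
where $u_z=(\chi\Hi\psi)'-\partial_t\psi$ and
\[\mathrm{Err}=\frac12\iint\Delta\,dh^xdh^x+\Big(\frac1\beta-\frac12\Big)\int\psi'\,dh^x+\int\psi\xi^x\,dh^x.\]
The same identity holds for $y$.

Write $\psi=(a-z)^{-1}+r_z$. The function $r_z=(\chi_0-1)/(a-z)$ vanishes on $J_7$, so it is smooth uniformly in $z$. Since $\Hi[(\cdot-z)^{-1}](a)=i\pi/(a-z)$,
\[u_z=\frac{i\pi(\chi_0-\chi)}{(a-z)^2}+\frac{i\pi\chi'}{a-z}+(\chi\Hi r_z)'.\]
The singularity at $z$ has cancelled: $u_z$ is supported in $J_4$, and all its derivatives in $a$ and $z$ are bounded. It follows that
\[\Gamma_t(z)=\int u_z\,(h_t^x-h_t^y)+\int\psi_z\,(\xi_t^x-\xi_t^y)\]
and its first two $z$-derivatives are bounded by $CK_t$, up to the real axis.

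We now bound the remaining terms under \eqref{eq:rig}. The kernel $\Delta$ equals $-\chi(a)\chi(b)/((a-z)(b-z))$ plus a uniformly smooth function. Integration by parts then gives
\[\mathrm{Err}\prec(\Im z)^{-2}+K_t(\Im z)^{-1}.\]
Thus the time integral of $|\mathrm{Err}|/N$ is $O_\prec(1/(N\eta))$. When we subtract \eqref{eq:ito} for $y$ from \eqref{eq:ito} for $x$, the martingale has quadratic variation at most
\[\frac CN\int\sum_j|\psi(x_j)-\psi(y_j)|^2dt\prec\int\frac{dt}{N^2(\Im z_t)^3}\le\frac1{(N\eta)^2}.\]
Stop it when \eqref{eq:rig} first fails. By the exponential martingale inequality, its supremum is $O_\prec(1/(N\eta))$ with overwhelming probability.

Take a union bound over a polynomially fine net of starting points $z_0$, and use continuity in $z$. We find that $S_t(z)=\bar S_t(z)+O_\prec(N^{-1/2})$ for all $t\in[\tau,\tau_N]$ and $z=j/N+i\eta$, where
\[\bar S_t(z)=S_0(z+i\pi t)+\int_0^t\Gamma_s(z+i\pi(t-s))\,ds.\]
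Define $g=\frac1\pi\Im\bar S_\tau$ on $J_8$. The bounds on $\Gamma$ and \eqref{eq:K} give \eqref{eq:g} and $\|g\|_{C^2}\prec1$. They also give
\[\bar S_t(a+i\eta)-\bar S_\tau(a)\prec\eta+(t-\tau)^{1/2}\prec N^{-1/4},\]
which proves \eqref{eq:avg2}.
\end{proof}

\subsection{From averages to single particles}\label{sec:pointwise}
Let $\vartheta$ be the first time $t\ge\tau$ at which \eqref{eq:rig} or one of the bounds of Lemma \ref{lem:avg} fails. Then $\vartheta>\tau_N$ with overwhelming probability. All estimates below are for $\tau\le t<\vartheta\wedge\tau_N$.

Let $\cI=\{j:j/N\in J_8\}$. Choose a deterministic $A\prec1$ that bounds $|g|$ and all $|v_j|$ with $j\in\cI$. Choose a smooth $\zeta$ with values in $[0,1]$, equal to $0$ on $J_{11}$ and to $1$ outside $J_{10}$. Set
\[f=(1-\zeta)g+A\zeta,\qquad\Theta(a)=a-\frac{f(a)}N,\qquad w_j=v_j-f(x_j)=N(\Theta(x_j)-y_j).\]
Then $f\ge g$ and $\|f\|_{C^2}\prec1$. For $j\in\cI$, the inequality $w_j>0$ forces $j/N\in J_9$.

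Fix such a $j$, and put $p_{jk}=N^{-1}P_\eta((j-k)/N)$. We have $\sum_{k\in\cI}p_{jk}=1+O(N^{-1/2})$. By \eqref{eq:avg}, \eqref{eq:avg2} and $f\ge g$,
\begin{equation}\label{eq:wavg}
\sum_{k\in\cI}p_{jk}w_k\le N^{C\epsilon-1/4}.
\end{equation}
By It\^o's formula,
\[dw_j=-\sqrt{\tfrac2{\beta N}}f'(x_j)\,dB_j+\Big[\Theta'(x_j)b_j^x-b_j^y-\frac{f''(x_j)}{\beta N}\Big]dt.\]
We insert \eqref{eq:drift}. Only $O(N)$ indices $k\notin\cI$ contribute, and each contributes $O_\prec(1/N)$ because it is macroscopically far from $j$. The terms containing $\Hi\chi$ contribute $O_\prec(1)$. For $k\in\cI$, set
\[X_{jk}=\Theta(x_j)-\Theta(x_k),\qquad Y_{jk}=y_j-y_k,\qquad1+e_{jk}=\Big(\frac{X_{jk}}{x_j-x_k}\Big)^2.\]
Then $e_{jk}=e_{kj}\prec1/N$, and $\Theta'(x_j)/(x_j-x_k)=(1+e_{jk})/X_{jk}+O_\prec(1/N)$. So the drift of $w_j$ is
\begin{equation}\label{eq:wdrift}
\sum_{k\in\cI,\,k\ne j}\Big(\frac{1+e_{jk}}{X_{jk}}-\frac1{Y_{jk}}\Big)+O_\prec(K_t).
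\end{equation}

The following inequality spares us any estimate on small gaps. If $XY>0$ and $|e|\le1/4$, then
\begin{equation}\label{eq:elem}
(X-Y)\Big(\frac{1+e}X-\frac1Y\Big)\le-\frac{(X-Y)^2}{2XY}+4e^2.
\end{equation}
To see this, put $r=X/Y$, so that the left side is $-(r-1)^2/r+e(r-1)/r$. If $|r-1|\ge2|e|$, half of the first term absorbs the second. Otherwise $r\ge1/2$, and the second term is at most $4e^2$.

Let $q=80$, $\varphi(w)=w_+^q$ and $\mathcal V_t=\sum_{j\in\cI}\varphi(w_j)$. In the drift of $\mathcal V$, symmetrize the double sum coming from \eqref{eq:wdrift} and apply \eqref{eq:elem}. Here we use
\[w_j-w_k=N(X_{jk}-Y_{jk}),\qquad0\le\frac{\varphi'(w_j)-\varphi'(w_k)}{w_j-w_k}\le\varphi''(w_j)+\varphi''(w_k).\]
We find that the drift of $\mathcal V$ is at most
\[-\frac14\sum_{j\ne k}\frac{(\varphi'(w_j)-\varphi'(w_k))(w_j-w_k)}{NX_{jk}Y_{jk}}+N^{C\epsilon}\sum_j\big(K_t\varphi'(w_j)+\varphi''(w_j)\big).\]
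By \eqref{eq:rig}, $|X_{jk}|$ and $|Y_{jk}|$ are at most $|j-k|/N+\eta$. Hence $1/(NX_{jk}Y_{jk})\ge cp_{jk}/\eta$. By \eqref{eq:wavg}, the first term is therefore at most
\[-\frac c\eta\sum_j\varphi'(w_j)\sum_kp_{jk}(w_j-w_k)\le-\frac c\eta\sum_j\varphi'(w_j)\Big(\frac{w_j}2-N^{C\epsilon-1/4}\Big).\]
Since $\eta^{1/2}=N^{-1/4}$, Young's inequality bounds the drift of $\mathcal V$ by
\[-\frac c\eta\mathcal V_t+\frac N\eta\big(N^{C\epsilon-1/4}K_t\big)^q.\]
Multiply $\mathcal V_t$ by $e^{c(t-\tau)/\eta}$, stop at $\vartheta\wedge\tau_N$, and take expectations using \eqref{eq:K}. The initial value is polynomially bounded and is damped by $e^{-c\log^2N}$. Thus
\[\E[\mathcal V_{\tau_N};\,\vartheta>\tau_N]\le N^{1+q(C\epsilon-1/4)}.\]
Choose $\epsilon$ so that $C\epsilon\le1/100$. By Markov's inequality, $\max_\cI w_j(\tau_N)\le\frac12N^{-1/5}$ with probability at least $1-C/N$. For $j/N\in J_{12}$ we have $f(x_j)=g(j/N)+O_\prec(1/N)$, so this is the upper bound in \eqref{eq:close}. The lower bound follows in the same way, with $f=(1-\zeta)g-A\zeta$ and $\varphi(w)=w_-^q$. Proposition \ref{prop:coupling} is proved. \qed

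\section{From tightness to convergence}\label{sec:conv}
For each type, let $\Xi_n$ be the upper semicontinuous version of $\kappa\cF_n-m_n$ on $(-1,1)$. Let $\Xi_N^\circ$ be that of $\kappa\cF^\circ-m_N$, on $\T$ or restricted to $(0,1)$. An arrow, as in $\vec\Xi_n$, denotes the triple formed by the three types.

We give the $[-\infty,\infty]$-valued upper semicontinuous functions the sup-vague topology. In it, $u_n\to u$ if $\limsup\sup_Ku_n\le\sup_Ku$ for compact $K$ and $\liminf\sup_Ou_n\ge\sup_Ou$ for open $O$. This space is compact and metrizable, and adding a continuous function is a continuous operation on it. Two sequences related by $\approx$ on $J$ have the same limits in the interior of $J$. We identify a limit $u$ with the set of points $(a,u(a))$ at which $u(a)>-\infty$. Recall that a Cox process is a Poisson process with a random intensity.

We record the large-scale fluctuations separately. Let $X_n$ be $h_n$ times a fixed cutoff equal to $1$ on $[-2,2]$, and let $Y_N=h^\circ$. Both are tight in $H^{-3}$, by \eqref{eq:hs}, \eqref{eq:out} and Theorem \ref{thm:circ}(c). They converge in law to Gaussian fields $X$ and $Y$, by Johansson's central limit theorem for polynomial linear statistics \cite{J} and by Theorem \ref{thm:circ}(c).

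The next statement is deduced from \cite{PZ,LNPZ} in the appendix.

\begin{proposition}\label{prop:pz}
For each type, $\Xi_N^\circ$ converges in law to a Cox process $\Xi^\circ$ with intensity $\cD\otimes\mu$. Here $\cD$ is a finite nonatomic random measure on $\T$ with $\E\cD(\T)=\infty$, and $\mu$ is a deterministic measure with $\mu(s,\infty)\asymp e^{-2s}$ on $\R$.
\end{proposition}

\subsection{Shifts of the circular field}
Let $\psi$ be smooth and real on $\T$, with mean zero. Put
\[\langle\psi,Y\rangle=2\pi^2\beta\sum_k|k|\,\hat\psi_k\overline{\hat Y_k},\qquad\cE_\psi=\exp\big(\langle\psi,Y\rangle-\tfrac12\langle\psi,\psi\rangle\big).\]
The variable $\langle\psi,Y\rangle$ has variance $\langle\psi,\psi\rangle$. So $\E\cE_\psi=1$, and the $\cE_\psi$ span a dense subspace of $L^2(\sigma(Y))$. According to the type, let $\psi^\sharp$ denote $\pi\kappa\psi$, $-\pi\kappa\psi$ or $\pi\kappa\,\mathrm{p.v.}\int_\T\cot\pi(\cdot-b)\psi(b)\,db$.

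\begin{lemma}\label{lem:cm}
For every subsequential limit $(Y,\vec\Xi^\circ)$ and every bounded measurable $\Psi$,
\begin{equation}\label{eq:cm}
\E\big[\Psi(\vec\Xi^\circ)\,\cE_\psi\big]=\E\,\Psi(\vec\Xi^\circ+\psi^\sharp).
\end{equation}
\end{lemma}
\begin{proof}
Following Johansson \cite{J}, change variables by $y_j\mapsto y_j+\psi(y_j)/N$. The logarithm of the Jacobian times the ratio of densities is
\[\frac\beta2\sum_{j,k}\Big[\frac{\pi(\psi(y_j)-\psi(y_k))}{N\tan\pi(y_j-y_k)}-\frac{\pi^2(\psi(y_j)-\psi(y_k))^2}{2N^2\sin^2\pi(y_j-y_k)}\Big]+\Big(1-\frac\beta2\Big)\frac1N\sum_j\psi'(y_j)+O(N^{-1}),\]
with the diagonal terms defined by continuity. Insert $\sum_j\delta_{y_j}=N\,da+dh^\circ$ and use $|h^\circ|\le N^\epsilon$. The expression becomes $\langle\psi,Y_N\rangle-\frac12\langle\psi,\psi\rangle+o(1)$ in probability. Its exponential has mean one and converges in law to $\cE_\psi$, so it is uniformly integrable.

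The change of variables alters $h^y$ by $-\psi+o(1)$ in the sense of distributions. By Lemma \ref{lem:det} with $g=\psi$ and the formula for $R^y$, it replaces the limit $\vec\Xi^\circ$ by $\vec\Xi^\circ-\psi^\sharp$. This holds on all of $(0,1)$, since $\delta$ is arbitrary. Hence $\E\Psi(\vec\Xi^\circ)=\E[\Psi(\vec\Xi^\circ-\psi^\sharp)\cE_\psi]$ for continuous $\Psi$, which is equivalent to \eqref{eq:cm}.
\end{proof}

\begin{lemma}\label{lem:struct}
\begin{enumerate}
\item[(a)] For each type, $(Y_N,\Xi_N^\circ)$ converges in law.
\item[(b)] After multiplying $\cD$ by a constant, $\mu(ds)=2e^{-2s}ds$. Given $Y$ and $\cD$, the process $\Xi^\circ$ is Poisson with intensity $\cD\otimes\mu$.
\item[(c)] In any subsequential limit, the first two types $\Xi^{\circ,+}$ and $\Xi^{\circ,-}$ almost surely have no points at a common location.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By \eqref{eq:cm}, the law of $\Xi^\circ$ determines that of $(Y,\Xi^\circ)$.

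(b) By \eqref{eq:cm}, the law of $\Xi^\circ+\psi^\sharp$ has density $\E[\cE_\psi\mid\Xi^\circ]\in L^2$ with respect to that of $\Xi^\circ$. In particular, its relative entropy is finite. Choose $\psi$ so that $\psi^\sharp$ equals a given constant $t$ on an arc. Fix $s<s'$, and condition on the number of points over the arc that lie above $s$. The number above $s'$ is then binomial under both laws, with respective parameters
\[\frac{\mu(s'-t,\infty)}{\mu(s-t,\infty)}\qquad\text{and}\qquad\frac{\mu(s',\infty)}{\mu(s,\infty)}.\]
By the chain rule, the relative entropy is at least the expected number of points above $s$ times the relative entropy of the two Bernoulli laws. This expected number is infinite, by $\E\cD(\T)=\infty$ and rotation invariance. So the two parameters agree for all $s,s',t$. Thus $\mu(s,\infty)$ is an exponential function, and Proposition \ref{prop:pz} fixes its rate.

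By the law of large numbers as $s\to-\infty$, the measure $\cD$ is a function of $\Xi^\circ$. The process $\Xi^\circ+\psi^\sharp$ is a Cox process of the same form, with $e^{2\psi^\sharp}\cD$ in place of $\cD$. The two laws are thus mixtures of the same Poisson laws, and the density $\E[\cE_\psi\mid\Xi^\circ]$ is a function of $\cD$. As this holds for all $\psi$, the fields $Y$ and $\Xi^\circ$ are independent given $\cD$.

(c) The sum $\Sigma=\Xi^{\circ,+}+\Xi^{\circ,-}$ is unchanged by the shifts in \eqref{eq:cm}. So it is independent of $Y$, and \eqref{eq:cm} holds conditionally on $\Sigma$. On the event $\Sigma\not\equiv-\infty$, choose a $\Sigma$-measurable point $a$ with $\Sigma(a)>-\infty$. Given $\Sigma$, the laws of the finite variables $\Xi^{\circ,+}(a)$ and $\Xi^{\circ,+}(a)+\pi\kappa\psi(a)$ are within total variation distance
\[\E|\cE_\psi-1|\le\big(e^{\langle\psi,\psi\rangle}-1\big)^{1/2}.\]
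Almost surely, this holds for all mean-zero trigonometric polynomials $\psi$ with rational coefficients. Since $\sum1/k=\infty$, we can make $\langle\psi,\psi\rangle\to0$ while $\psi(a)\to\infty$. This is impossible, so the event has probability zero.
\end{proof}

\subsection{Transfer to the Gaussian ensemble}
Fix $k\ge1$. Put $N=\lfloor n/k\rfloor$ and $T_l(a)=F^{-1}((l-1+a)/k)$ for $1\le l\le k$.

\begin{proposition}\label{prop:transfer}
There is a coupling of $X$ with independent copies $Y^1,\dots,Y^k$ of $Y$, and there are continuous functions $\vec Q_l$ on $J_{15}$ determined by these fields, with the following property. Suppose that $(X_n,\vec\Xi_n)\Rightarrow(X,\vec\Xi)$ and $(Y_N,\vec\Xi_N^\circ)\Rightarrow(Y,\vec\Xi^\circ)$ along a subsequence. Then, given $X$, the restrictions of the $\vec\Xi\circ T_l$ to the interior of $J_{15}$ are independent. Almost surely, the conditional law of the $l$-th one is the law of $\vec\Xi^\circ$ given $Y=Y^l$, shifted by $\vec Q_l$.
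\end{proposition}
\begin{proof}
Use the windows $((l-1)N,N)$ as in Remark \ref{rmk:many}, with a common $T$ whose derivative is bounded uniformly in $n$. On $J_1$, their charts converge smoothly to the $T_l$. We apply Proposition \ref{prop:coupling} twice.

\emph{First application.} Take $\tau=1$, independent initial data, and $\delta/20$ in place of $\delta$. Sum \eqref{eq:close} against a test function. This shows that, at the final time, $h^\circ-h^x-(g-\bar h)\to0$ as a distribution near the original $J_1$. Also $\|g-\bar h\|_{C^2}$ is tight. A subsequential limit therefore gives a coupling $\mathbf V=(X,Y^1,\dots,Y^k)$ in which the $Y^l$ are independent and
\[g_l:=Y^l-X\circ T_l\in C^1(J_1).\]
We fix this coupling once and for all.

\emph{Second application.} By Skorokhod's theorem, we can sample $x(0)$ given $X$ so that $X_n(0)\to X$ in probability. Likewise we sample each circular configuration $y^l(0)$ given $Y^l$, so that $Y_N^l(0)\to Y^l$. We make these choices independently given $\mathbf V$. Each system in \eqref{eq:sde} is autonomous. Hence, given $\mathbf V$, the processes $y^l$ are independent, the law of $y^l$ depends only on $Y^l$, and the law of $x$ depends only on $X$.

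Now let $\tau\to0$ sufficiently slowly as $n\to\infty$. By \eqref{eq:g}, $g-\bar h_{\tau_N}\to g_l$ in $C^1(J_8)$ in probability. By reversibility and the spectral theorem,
\[\E|\Psi(x(t))-\Psi(x(0))|^2\le\frac{2t}{\beta N}\E|\nabla\Psi|^2,\]
which is $O(t)$ for a smooth linear statistic $\Psi$. The same holds for $y^l$. Together with tightness, this gives $X_n(\tau_N)\to X$ and $Y_N^l(\tau_N)\to Y^l$ in probability.

When no eigenvalue lies outside $[-2,2]$, the remainders $R^x$ and $R^y$ are integrals of $X_n$ and $Y_N^l$ against smooth kernels. So the function $\kappa Q+m_N-m_n$ from \eqref{eq:compare} converges uniformly, in probability, to a function of $\mathbf V$. This defines $\vec Q_l$.

Finally, let $\Psi_1,\dots,\Psi_k$ be continuous functionals. At time $\tau_N$, each $\E[\Psi_l(\vec\Xi_N^{\circ,l})\mid Y^l]$ converges weakly in $L^2$ to $\E[\Psi_l(\vec\Xi^\circ)\mid Y=Y^l]$. Because the $Y^l$ are independent, the product converges weakly to the product of the limits. So in any joint limit, the $\vec\Xi^{\circ,l}$ are independent given $\mathbf V$ and have the stated conditional laws. Likewise, the law of $\vec\Xi$ given $\mathbf V$ depends only on $X$. By \eqref{eq:compare}, $\vec\Xi\circ T_l=\vec\Xi^{\circ,l}+\vec Q_l$, which proves the claim.
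\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:count} and \ref{thm:pot}]
Let $(X,\vec\Xi)$ be a subsequential limit. Apply Proposition \ref{prop:transfer} with $k=1$ and arbitrarily small $\delta$, together with Lemma \ref{lem:struct}. This gives three facts.
\begin{itemize}
\item For each type, the law of $\Xi$ given $X$ does not depend on the subsequence.
\item This law is that of a Cox process whose intensity is a nonatomic measure times $2e^{-2s}ds$.
\item The first two types $\Xi^+$ and $\Xi^-$ have no points at a common location.
\end{itemize}
Next take $k=2^r$, passing to further subsequences, and let $\delta\to0$. Given $X$, the restrictions of $\vec\Xi$ to the $k$ intervals $T_l((0,1))$ are independent.

A marked point process with distinct locations, no fixed atoms and independent increments is Poisson \cite[Theorem 12.10]{Ka}. We apply this conditionally on $X$ to the third type. We also apply it to the union of the first two types, with the sign included in the mark. It follows that, given $X$, each type is a Poisson process, and $\Xi^+$ and $\Xi^-$ are independent. Their intensities are $Z^+$, $Z^-$ and $Z$ times $2e^{-2s}ds$. These three measures are nonatomic, are functions of $X$, and do not depend on the subsequence.

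Let $I\subset(-1,1)$. Almost surely there are no points over the endpoints of $I$. Hence
\[\PP\Big(\sup_I\Xi_n^+\le s,\ \sup_I\Xi_n^-\le s'\Big)\longrightarrow\E\exp\big(-Z^+(I)e^{-2s}-Z^-(I)e^{-2s'}\big),\]
and similarly for the third type. These are the stated Gumbel laws. By Proposition \ref{prop:bulk}, the masses of $I$ are almost surely positive and finite. When $\alpha<1$, Propositions \ref{prop:bulk} and \ref{prop:edge} show that the total mass is finite and that the convergence extends to intervals that reach the edges.

Finally, consider the third type with $\alpha\ge1$. By \cite[Theorem 1.8]{BMP}, $(\kappa L_n(\pm1)-\alpha\log n)/\sqrt{\log n}$ converges to a nondegenerate centered Gaussian variable. So $\kappa L_n(\pm1)-m_n\ge\frac34\log\log n$ with probability at least $\frac12-o(1)$, and tightness fails.
\end{proof}

\section{Appendix}
We state the results of \cite{PZ,LNPZ} that we use, and deduce Proposition \ref{prop:pz} from them. By reflection, it is enough to treat $L^\circ$ and $\pi h^\circ$.

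Put $M=N-1$ and $\theta=2\pi a$. The circular characteristic polynomial at $e^{i\theta}$ can be written as $\Phi-e^{i(U+N\theta)}\overline\Phi$. Here $\Phi=\Phi^*_M(e^{i\theta})$ is the reversed orthogonal polynomial, whose law is rotation invariant, and $U$ is an independent uniform angle \cite[Section 1.1]{PZ}. Let $\phi=-2\Im\log\Phi$, and let $[\,\cdot\,]\in[0,2\pi)$ denote reduction modulo $2\pi$. Then
\begin{equation}\label{eq:opuc}
e^{2L^\circ}=2|\Phi|^2-2\Re\big(e^{-i(U+N\theta)}\Phi^2\big),\qquad2\pi h^\circ=\phi+\pi-[U+N\theta+\phi].
\end{equation}
For an integer $k$, let $\theta_j=2\pi jk/M$, $1\le j\le\lceil M/k\rceil$. For $t\in[-2\pi k,0]$, define in the two cases respectively
\[D_j(t)=\Phi(\theta_j+t/M)^2e^{-iN\theta_j-2m_M/\kappa},\qquad D_j(t)=e^{\phi(\theta_j+t/M)-2m_M/\kappa}.\]
Put $W(D)=\max_t\log|D(t)|$.

\begin{theorem}[{\cite[Section 1]{PZ}; \cite{LNPZ} for (c)}]\label{thm:PZ}
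In each of the two cases there are a finite nonatomic random measure $\cD$ on the circle and deterministic measures $\nu_k$ on $C([-2\pi k,0],\mathbb C)$ with the following properties.
\begin{enumerate}
\item[(a)] Fix $K$. Consider the points $(\theta_j,D_j)$, and the points of a Cox process with intensity $\cD\otimes\nu_k$, both restricted to $|W|\le K$. They can be coupled so that, as $N\to\infty$ and then $k\to\infty$, they are in bijection with probability tending to one, and the largest distance between matched points tends to zero in probability. Functions are compared in the uniform norm.
\item[(b)] $\PP(\frac\kappa2\max_jW(D_j)\le s)\to\E\exp(-c\,\cD(\T)e^{-2s})$ for some $c>0$. In the first case the same holds for $\kappa\max L^\circ-m_N$, with another constant.
\item[(c)] The variable $1/\cD(\T)$ is exponentially distributed. In particular $\E\cD(\T)=\infty$.
\end{enumerate}
\end{theorem}

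\begin{proof}[Proof of Proposition \ref{prop:pz}]
A rotation by $b$ preserves the law of $\Phi$ and changes $U$ by $Nb$. So replacing $U$ by any deterministic value amounts, in law, to a rotation by $O(1/N)$. This does not affect the limit points of $\Xi_N^\circ$. We take $U=0$ in the first case, and $U=u-2m_M/\kappa$ with arbitrary $u$ in the second. Define, respectively,
\begin{align*}
q(D,u)&=\tfrac\kappa2\max_t\log\big(2|D(t)|-2\Re(e^{-it}D(t))\big),\\
q(D,u)&=\tfrac\kappa2\sup_t\big(\log|D(t)|+\pi-\big[u+t+\log|D(t)|\big]\big).
\end{align*}
Note that $N\theta_j\equiv\theta_j$ modulo $2\pi$. By \eqref{eq:opuc}, the maximum of $\kappa\cF^\circ-m_M$ on the $j$-th arc is $q(D_j,u+\theta_j)$, except for an error $t/M$ in the phase.

In the first case, $e^{2q/\kappa}$ is Lipschitz in $D$ and does not depend on $u$. In the second case we use monotonicity, through the identity
\[r-[v+r]=2\pi\lfloor(v+r)/2\pi\rfloor-v.\]
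It shows that $q(D,u)+\kappa u/2$ is nondecreasing in $u$. It also shows that changing $\log|D|$ and the phase by at most $\epsilon/2$ gives a value between $q(D,u-\epsilon)-\kappa\epsilon$ and $q(D,u+\epsilon)+\kappa\epsilon$. Whether $q$ exceeds a fixed level depends only on the region where $|D|$ is bounded below, and there $\log|D|$ is Lipschitz in $D$.

Let $K\to\infty$ with $k$, so slowly that Theorem \ref{thm:PZ}(a) still holds. Put
\[\mu_k(u,s)=\nu_k\{D:|W(D)|\le K,\ q(D,u)>s\}.\]
The Laplace transform of $\cD(\T)$ is strictly decreasing. So (a) and (b) give $\nu_k\{|W|\le K,\ \frac\kappa2W>s\}\to ce^{-2s}$. We have $q\le\frac\kappa2W+C$ in both cases, and $q\ge\frac\kappa2W-C$ in the second. Thus, as $k\to\infty$ and uniformly in $u$,
\begin{equation}\label{eq:mubound}
\mu_k(u,s)\le Ce^{-2s}+o(1),\qquad\text{and in the second case}\quad\mu_k(u,s)\ge ce^{-2s}-o(1).
\end{equation}

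Let $\Xi^\circ$ be any limit point. Fix finitely many disjoint closed arcs $A_r$, levels $s_r$, and $\epsilon>0$. Set
\[E_k^\pm=\E\exp\Big(-\sum_r\int_{A_r}\mu_k(u+\theta\pm\epsilon,\ s_r\mp2\kappa\epsilon)\,\cD(d\theta)\Big).\]
Theorem \ref{thm:PZ}(a) and the preceding remarks give, as $k\to\infty$ and uniformly in $u$,
\begin{equation}\label{eq:sandwich}
E_k^+-o(1)\le\PP(\Xi^\circ\le s_r\text{ on }A_r\text{ for all }r)\le E_k^-+o(1).
\end{equation}
Here small displacements of the endpoints of the arcs are harmless, by \eqref{eq:mubound} and because $\cD$ has no atoms.

Apply \eqref{eq:sandwich} to a single arc $A$ of length $\epsilon$ with $\PP(\cD(A)>0)>0$, using different values of $u$ on the two sides. By the monotonicity in $u$, and the strict monotonicity of the Laplace transform of $\cD(A)$,
\[\mu_k(u',s+3\kappa\epsilon)\le\mu_k(u,s-3\kappa\epsilon)+o(1)\qquad\text{uniformly in }u,u'.\]
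By Helly's theorem, there are then a subsequence of $k$ and a measure $\mu$ such that $\mu_k(u,s)\to\mu(s,\infty)$ at every continuity point $s$, uniformly in $u$. Letting $\epsilon\to0$ in \eqref{eq:sandwich}, we get at continuity points
\[\PP(\Xi^\circ\le s_r\text{ on }A_r\text{ for all }r)=\E\exp\Big(-\sum_r\cD(A_r)\,\mu(s_r,\infty)\Big).\]
The right side does not depend on the limit point. So $\Xi_N^\circ$ converges to the Cox process with intensity $\cD\otimes\mu$. Finally, $\mu(s,\infty)\asymp e^{-2s}$ follows from Theorem \ref{thm:PZ}(b) in the first case, and from \eqref{eq:mubound} in the second.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AZ} F. Augeri, O. Zeitouni, Maximum of the characteristic polynomial of random Jacobi matrices, arXiv:2512.13289.
\bibitem{B} P. Bourgade, Extreme gaps between eigenvalues of Wigner matrices, J. Eur. Math. Soc. 24 (2022).
\bibitem{BEY} P. Bourgade, L. Erd\H os, H.-T. Yau, Universality of general $\beta$-ensembles, Duke Math. J. 163 (2014).
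\bibitem{BEYY} P. Bourgade, L. Erd\H os, H.-T. Yau, J. Yin, Fixed energy universality for generalized Wigner matrices, Comm. Pure Appl. Math. 69 (2016).
\bibitem{BLZ} P. Bourgade, P. Lopatto, O. Zeitouni, Optimal rigidity and maximum of the characteristic polynomial of Wigner matrices, Geom. Funct. Anal. 35 (2025); arXiv:2312.13335.
\bibitem{BMP} P. Bourgade, K. Mody, M. Pain, Optimal local law and central limit theorem for $\beta$-ensembles, Comm. Math. Phys. 390 (2022); arXiv:2103.06841.
\bibitem{CL1} E. C\'epa, D. L\'epingle, Diffusing particles with electrostatic repulsion, Probab. Theory Related Fields 107 (1997).
\bibitem{CL2} E. C\'epa, D. L\'epingle, Brownian particles with electrostatic repulsion on the circle: Dyson's model for unitary random matrices revisited, ESAIM Probab. Stat. 5 (2001).
\bibitem{CMN} R. Chhaibi, T. Madaule, J. Najnudel, On the maximum of the C$\beta$E field, Duke Math. J. 167 (2018); arXiv:1607.00243.
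\bibitem{CFLW} T. Claeys, B. Fahs, G. Lambert, C. Webb, How much can the eigenvalues of a random Hermitian matrix fluctuate?, Duke Math. J. 170 (2021).
\bibitem{FHK} Y. Fyodorov, G. Hiary, J. Keating, Freezing transition, characteristic polynomials of random matrices, and the Riemann zeta function, Phys. Rev. Lett. 108 (2012).
\bibitem{FS} Y. Fyodorov, N. Simm, On the distribution of the maximum value of the characteristic polynomial of GUE random matrices, Nonlinearity 29 (2016).
\bibitem{HL} J. Huang, B. Landon, Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general $\beta$ and potentials, Probab. Theory Related Fields 175 (2019).
\bibitem{JM} T. Jiang, S. Matsumoto, Moments of traces of circular beta-ensembles, Ann. Probab. 43 (2015); arXiv:1102.4123.
\bibitem{J} K. Johansson, On fluctuations of eigenvalues of random Hermitian matrices, Duke Math. J. 91 (1998).
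\bibitem{Ka} O. Kallenberg, \emph{Foundations of Modern Probability}, 2nd ed., Springer, 2002.
\bibitem{LNPZ} G. Lambert, J. Najnudel, E. Paquette, O. Zeitouni, The mass of the critical C$\beta$E chaos, arXiv:2611.38764.
\bibitem{LSY} B. Landon, P. Sosoe, H.-T. Yau, Fixed energy universality of Dyson Brownian motion, Adv. Math. 346 (2019).
\bibitem{LZ} T. Lyons, W. Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result, Ast\'erisque 157--158 (1988).
\bibitem{PZ} E. Paquette, O. Zeitouni, The extremal landscape for the C$\beta$E ensemble, Forum Math. Sigma 13 (2025); arXiv:2209.06743.
\bibitem{Sh} M. Shcherbina, Change of variables as a method to study general $\beta$-models: bulk universality, J. Math. Phys. 55 (2014).
\bibitem{SW} P. Sosoe, P. Wong, Local semicircle law in the bulk for Gaussian $\beta$-ensemble, J. Stat. Phys. 148 (2012).
\end{thebibliography}
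\end{document}
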